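\documentclass[11pt]{amsart}

\usepackage{amssymb,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newlist{theoremitems}{enumerate}{1}
\setlist[theoremitems]{label=\textup{(\roman*)},ref=(\roman*),leftmargin=2.3em,topsep=.3em,itemsep=.3em}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\VN}{\operatorname{VN}}

\begin{document}

\title[Failure of Noncommutative Local Smoothing]{Failure of Noncommutative Local Smoothing over Finite Fields and a Nonsofic Hyperbolic Group}
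\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that local smoothing over finite fields fails for waves with coefficients in a tracial von Neumann algebra. Let \(\F\) have odd order \(q\), let \(n\ge3\), and let \(U(t)\) be the Schr\"odinger group on \(\F^n\). For every set of times \(T\subset\F\) we construct an operator-valued function \(F\) such that, for \(2\le p\le4\),
\begin{equation*}
 \|U(t)F\|_p\le1\quad(t\notin T),\qquad
 \|U(t)F\|_p\ge\tfrac15\,q^{\gamma_n(1/2-1/p)}\quad(t\in T),
\end{equation*}
where \(\gamma_n\ge1/2\) and \(\gamma_n\sim2n/9\). The operator-valued local smoothing, Bochner--Riesz and restriction conjectures are therefore false in this setting. The Kakeya theorems of Dvir and of Ellenberg, Oberlin and Tao also have no operator-valued extension. In the real plane, we prove that the operator-valued sums-differences exponent equals \(2\) for every finite set of at least two rational times, in contrast with the scalar bound \(7/4\) of Katz and Tao.

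The coefficients come from nonpositively curved amalgams of finite groups. Applying the polynomial method to an amalgam of the same kind gives a word-hyperbolic group that is not sofic. The Euclidean estimate with continuous time in higher dimensions remains open, as does the finite field estimate with matrix coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A scalar wave that is spread out at time zero can concentrate later, but only for a small fraction of the time. Sogge's local smoothing conjecture makes this precise~\cite{sogge}. On \(\R^d\), at frequency \(N\) and for \(2\le p\le2d/(d-1)\), the \(L^p\) norm averaged over a unit time interval should exceed the initial norm by a factor of at most \(C_\varepsilon N^\varepsilon\). Guth, Wang and Zhang proved this for \(d=2\)~\cite{gwz}, and OpenAI has announced a proof for every \(d\); see the exposition~\cite{wang}.

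Lai and Liu extended the planar estimate to waves with coefficients in any semifinite tracial von Neumann algebra \(\M\), with a constant independent of \(\M\)~\cite[Theorem~1.1]{ll}. Their argument uses the exponent \(p=4\). It leaves open whether the theory in higher dimensions is equally insensitive to the coefficients. Related operator-valued questions arise for the von Neumann algebras of higher rank lattices~\cite{dls}. We answer the question negatively in the finite field model of Wolff~\cite{wolff} and of Mockenhaupt and Tao~\cite{mt}.

Let \(\F\) be a field of odd order \(q\) with a nontrivial additive character \(\chi\). We write \(\E\) for the average over a finite set. For a function \(F:\F^n\to L^p(\M)\), where \(\M\) has trace \(\tau\), put
\[
 \|F\|_p^p=\E_z\,\tau(|F(z)|^p).
\]
For \(t\in\F\), the operator \(U(t)\) multiplies the character \(z\mapsto\chi(z\cdot\xi)\) by \(\chi(t\,\xi\cdot\xi)\). In null coordinates, the wave equation in \(d=n+1\) space variables has the symbol \(\chi(t\,\xi\cdot\xi/\kappa)\), where \(\kappa\ne0\). Thus \(U(t)\) is its restriction to the frequencies with \(\kappa=1\), and lower bounds for \(U(t)\) are also lower bounds for the wave equation.

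The local smoothing estimate in this model reads
\begin{equation}\label{intro:ls}
 \bigl(\E_t\|U(t)F\|_p^p\bigr)^{1/p}\le C_{n,p,\varepsilon}\,q^{\sigma(p)+\varepsilon}\|F\|_p,
 \qquad \sigma(p)=\max\bigl\{0,\,n\bigl(\tfrac12-\tfrac1p\bigr)-\tfrac1p\bigr\}.
\end{equation}
The two branches of \(\sigma(p)\) meet at \(p=2+2/n=2d/(d-1)\). For scalar functions, \eqref{intro:ls} is a form of the restriction conjecture of~\cite{mt}, by the identity~\eqref{app:pseudo} below. For \(n=1\), which corresponds to the plane of~\cite{ll}, it holds uniformly in \(\M\) (Remark~\ref{pre:plane}). We prove that for \(n\ge3\) there is no \(p>2\) at which the loss \(q^\varepsilon\) is uniform in \(\M\).

\subsection{Main results and applications}
We state the counterexample for waves in (A) and the underlying failure of the Kakeya theorems in (B). The same construction determines the sums-differences exponent of the real plane in (C). In (D) we turn to the groups that supply the coefficients.

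\medskip
\paragraph{\textbf{(A) Waves with prescribed times of concentration.}}
Put
\begin{equation}\label{intro:gamma}
 \gamma_n=\begin{cases}1/2,&n=3,4,\\ \lfloor2n/3\rfloor/3,&n\ge5,\end{cases}
 \qquad\qquad p_n=2+\frac2{n-\gamma_n}\,.
\end{equation}
Then \(2+2/n<p_n<4\). We write \(\VN(\Lambda)\) for the von Neumann algebra of a discrete group \(\Lambda\).

\begin{theorem}\label{thm:wave}
Let \(n\ge3\) and let \(T\subset\F\) be nonempty. There are a finitely presented group \(\Lambda\), a matrix algebra \(\M\) over \(\VN(\Lambda)\) with a finite trace, and a function \(F:\F^n\to\M\) such that, for all \(2\le p\le4\),
\begin{equation}\label{intro:wave}
 \|U(t)F\|_p\le1\quad(t\notin T),\qquad
 \|U(t)F\|_p\ge\tfrac15\,q^{\gamma_n(1/2-1/p)}\quad(t\in T).
\end{equation}
\end{theorem}

Let \(\Pi\) be the Fourier multiplier on \(\F\times\F^n\) that retains the characters \(\chi(t\,\xi\cdot\xi+z\cdot\xi)\) and annihilates the others. It is the model of a thin Bochner--Riesz shell. The extension operator of the paraboloid is
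\[
 \mathcal Eg(t,z)=\E_\xi\,\chi(t\,\xi\cdot\xi+z\cdot\xi)\,g(\xi).
\]
As in~\cite{mt}, the norm of \(\mathcal Eg\) is taken with counting measure. For scalar functions, both operators are conjectured to have norm \(O(q^\varepsilon)\) at \(p=2+2/n\).

\begin{corollary}\label{cor:fail}
Let \(n\ge3\) and \(2<p\le4\). There is an absolute constant \(c>0\) such that, for every \(q\), each of the following holds for some finite coefficient algebra.
\begin{theoremitems}
\item\label{cor:ls} The best constant in \((\E_t\|U(t)F\|_p^p)^{1/p}\le C\|F\|_p\) is at least \(cq^{\gamma_n(1/2-1/p)}\). In particular, \eqref{intro:ls} does not hold uniformly in \(\M\) for any \(2<p<p_n\).
\item\label{cor:br} The norm of \(\Pi\) on \(L^p\) is at least \(cq^{\gamma_n(1/2-1/p)}\).
\item\label{cor:ext} The norm of \(\mathcal E:L^p\to\ell^p\) is at least \(cq^{1/p-(n-\gamma_n)(1/2-1/p)}\). This is a positive power of \(q\) for \(p<p_n\).
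\end{theoremitems}
\end{corollary}

\medskip
\paragraph{\textbf{(B) Nikodym sets and maximal functions.}}
The scalar forms of the estimates in (A) are conjectures. Their geometric counterparts are theorems. Dvir's method~\cite{dvir} shows that a subset of \(\F^*\times\F^n\) has density at least \(c_n>0\) if, for a fixed positive proportion of the points \(y\in\F^n\), it contains a punctured line \(\{(t,y+tv):t\ne0\}\). For a function \(w\) on \(\F\times\F^n\), put
\[
 N_vw(y)=\E_t\,w(t,y+tv).
\]
The Kakeya maximal theorem of Ellenberg, Oberlin and Tao~\cite{eot}, after the change of variables \((t,x)\mapsto(1/t,x/t)\), gives
\[
 \bigl\|\sup_v|N_vw|\bigr\|_s\le C_n\|w\|_s\qquad(s\ge n+1).
\]
With operator coefficients, sets become families of projections and the supremum becomes a common positive majorant. Both statements then fail by a power of \(q\).

\begin{theorem}\label{thm:nikodym}
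Let \(n\ge3\). There are a finitely presented group \(\Lambda\) and projections \(e_{t,x},f_{y,v}\in\VN(\Lambda)\), for \(t\in\F^*\) and \(x,y,v\in\F^n\), such that
\begin{equation}\label{intro:nikodym}
 f_{y,v}\le e_{t,y+tv},\qquad
 \tau\Bigl(\bigvee_vf_{y,v}\Bigr)\ge\frac1{17},\qquad
 \tau(e_{t,x})\le q^{-\gamma_n}.
\end{equation}
Put \(w(t,x)=e_{t,x}\) for \(t\ne0\) and \(w(0,x)=0\). For \(2\le s<\infty\), every \(W\) with \(W\ge N_vw\) for all \(v\) satisfies
\(\|W\|_s\ge\frac1{50}q^{\gamma_n/s}\|w\|_s\).
\end{theorem}

\medskip
\paragraph{\textbf{(C) Sums and differences in the plane.}}
The arithmetic approach to the Euclidean Kakeya problem, due to Bourgain~\cite{bourgain} and to Katz and Tao~\cite{kt}, uses only finitely many times. Let \(T\subset\Q\setminus\{0\}\) be finite. Consider finitely supported families of projections \((f_{y,v})_{y,v\in\R}\) and \((e_{t,x})_{t\in T,\,x\in\R}\) in an algebra with a normal faithful tracial state, subject to \(f_{y,v}\le e_{t,y+tv}\). Put
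\[
 N_T=\max_{t\in T}\Bigl\|\sum_xe_{t,x}\Bigr\|_2,\qquad
 N_0=\sum_y\tau\Bigl(\bigvee_vf_{y,v}\Bigr).
\]
For scalar coefficients these numbers count the points occupied by a set of lines at the times in \(T\) and at time zero. If the algebra is commutative and \(T=\{-1,\frac13,1,3\}\), the theorem of Katz and Tao~\cite{kt} gives \(N_0\le4N_T^{7/4}\), after a linear change of variables. Their arithmetic Kakeya conjecture predicts exponents arbitrarily close to \(1\) for suitable \(T\).

\begin{theorem}\label{thm:arith}
Let \(T\subset\Q\setminus\{0\}\) be finite, with \(|T|\ge2\). Every such family satisfies \(N_0\le N_T^2\). For each \(\varepsilon>0\) there are families in group von Neumann algebras with \(N_T\) arbitrarily large and \(N_0\ge N_T^{2-\varepsilon}\).
\end{theorem}

\medskip
\paragraph{\textbf{(D) The coefficient groups.}}
Theorem~\ref{thm:nikodym} measures projections by their trace. If the same subgroups acted approximately on a finite set, we could measure them instead by dimensions over \(\F\), and Dvir's argument would apply to those dimensions. Hence such approximate actions need not exist. Groups that admit them are called sofic; the notion is due to Gromov~\cite{gromov} and is recalled in Section~\ref{sof:poly}.

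\begin{theorem}\label{thm:sofic}
There is a word-hyperbolic group that is not sofic and has no torsion-free subgroup of finite index. It is an amalgam of finitely many finite abelian groups, and it acts properly and cocompactly on a two-dimensional \(\mathrm{CAT}(-1)\) complex.
\end{theorem}

In particular, this group is not residually finite. We understand that nonsofic groups, and hyperbolic groups that are not residually finite, were announced by OpenAI during 2026, and that rank obstructions in positive characteristic may occur in that work. We have not been able to compare the constructions. We claim no priority for those two existence statements or for the use of such obstructions. The proof below does not depend on them.

\subsection{The amalgamation argument}
We seek projections \(e_{t,x}\) of small trace such that, along each chosen line, those with \(t\in T\) have a common subprojection \(f_\ell\). At the other times the projections \(f_\ell\) of concurrent lines should be uncorrelated.

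A random affine function \(\phi\) on \(\F\times\F^n\) meets the first requirement. It vanishes at a given point with probability \(q^{-1}\), and on a whole line with probability \(q^{-2}\). It does not meet the second, because a line on which \(\phi\) vanishes lies in the zero set at every time. We therefore keep only local relations of this kind. Each point with time in \(T\) carries a finite group \(C_x\). Each line carries a finite group \(A_\ell\) that contains the groups of its points. No other relation is imposed.

The resulting presentation has many more relations than generators. Its consequences, however, are derived through planar diagrams. If the lines form no triangle, and no three point groups satisfy a relation inside \(A_\ell\), then these diagrams are nonpositively curved. The groups \(A_\ell\) embed in the amalgam and intersect only where they were glued (Lemma~\ref{am:lemma}). Their averaging projections have the required properties.

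The curvature criterion goes back to Gersten and Stallings~\cite{stallings}, and we use the form in~\cite{bh}. Replacing a linear system by a group in which only variables from a common equation commute is the solution group construction of Cleve, Liu and Slofstra~\cite{cls}. We pass from projections to waves by the usual transference between Fourier and Schur multipliers~\cite{nr}.

These results leave three cases unresolved. First, we do not decide the Euclidean operator-valued local smoothing estimate for \(d\ge3\). Adjacent \(\delta\)-cubes lie on many common \(\delta\)-tubes, so the Euclidean incidence graph has short cycles and Lemma~\ref{am:lemma} does not apply. Second, the finite field case \(n=2\) remains open. Third, our coefficients are not finite matrices. If \eqref{intro:ls} holds for matrices at some \(2<p\le2+2/n\), then the groups of Theorem~\ref{thm:wave} are not hyperlinear for large \(q\) (Corollary~\ref{app:matrix}).

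\medskip
\paragraph{\textbf{Organization.}}
Section~\ref{sec:pre} derives Theorem~\ref{thm:wave} from the projections of Proposition~\ref{pre:proj}. Section~\ref{sec:am} constructs those projections. Section~\ref{sec:app} proves Corollary~\ref{cor:fail} and Theorem~\ref{thm:nikodym}, and Section~\ref{sec:arith} proves Theorem~\ref{thm:arith}. Section~\ref{sec:sof} combines Lemma~\ref{am:lemma} with the polynomial method to prove Theorem~\ref{thm:sofic}.

\section{Preliminaries and reduction to projections}\label{sec:pre}

We collect the trace inequalities and the configurations of lines used below. Section~\ref{pre:reduction} states the main construction and deduces Theorem~\ref{thm:wave} from it.

\subsection{Traces and averaging projections}\label{pre:traces}
Let \(\tau\) be a normal faithful tracial state. We call two projections \(e,f\) \emph{uncorrelated} if \(\tau(ef)=\tau(e)\tau(f)\). Suppose that \(S=\sum_if_i\) is a finite sum of pairwise uncorrelated projections, and put \(\theta=\tau(S)\). Expanding \(\tau(S^2)\), and then applying the Cauchy--Schwarz inequality on the support \(\bigvee_if_i\) of \(S\), gives
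\begin{equation}\label{pre:spread}
 \|S\|_2^2\le\theta+\theta^2,\qquad
 \tau\Bigl(\bigvee_if_i\Bigr)\ge\frac\theta{1+\theta}\,.
\end{equation}
If instead \(S\ge0\) is supported by a nonzero projection \(e\), H\"older's inequality gives
\begin{equation}\label{pre:concentrated}
 \|S\|_s\ge\tau(S)\,\tau(e)^{1/s-1}\qquad(1\le s<\infty).
\end{equation}

The algebra \(\VN(\Lambda)\) is generated by the left translations \(\lambda(g)\) on \(\ell^2(\Lambda)\). Its trace is given by \(\tau(\lambda(g))=1_{g=1}\). A finite subgroup \(H\) defines the projection \(P_H=|H|^{-1}\sum_{h\in H}\lambda(h)\). For finite subgroups \(H,H'\),
\begin{equation}\label{pre:averaging}
 \tau(P_H)=\frac1{|H|},\qquad
 \tau(P_HP_{H'})=\frac{|H\cap H'|}{|H|\,|H'|},\qquad
 H'\subset H\ \Longrightarrow\ P_H\le P_{H'}.
\end{equation}

\subsection{Lines without triangles}\label{pre:lines}
Let \(E\) be a vector space over a field, and let \(T\) be a nonempty finite subset of that field. A \emph{line} is a pair \(\ell=(y,v)\in E\times E\). Its position at time \(t\) is \(\ell(t)=y+tv\), and \(v\) is its velocity. Two distinct lines meet at most once, and they do not meet if their velocities agree.

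A \emph{triangle over} \(T\) consists of distinct lines \(\ell_1,\ell_2,\ell_3\) and distinct times \(t_1,t_2,t_3\in T\) such that
\[
 \ell_3(t_1)=\ell_1(t_1),\qquad \ell_1(t_2)=\ell_2(t_2),\qquad \ell_2(t_3)=\ell_3(t_3).
\]
The three velocities are then distinct. Adding the displacements along the sides gives
\begin{equation}\label{pre:triangle}
 (t_2-t_1)v_1+(t_3-t_2)v_2+(t_1-t_3)v_3=0.
\end{equation}
The coefficients are nonzero and sum to zero, so \(v_1,v_2,v_3\) are collinear. A subset of a vector space with no three collinear points is called a \emph{cap}. Lines whose velocities lie in a cap therefore form no triangle.

We need a corresponding condition inside a group. A family \((C_i)\) of subgroups of a group \(A\) is \emph{\(3\)-independent} if no product of two or three nontrivial elements, taken from subgroups with distinct indices, equals the identity.

\begin{lemma}\label{pre:caps}
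Let \(\K\) be a finite field of order \(r\).
\begin{theoremitems}
\item\label{pre:cap-size} The space \(\K^m\) contains a cap with \(r^{\lfloor2m/3\rfloor}\) points.
\item\label{pre:cap-group} For \(h\in\{3,4\}\), the additive group \(\K^h\) contains a \(3\)-independent family of \(r^{h-2}\) subgroups isomorphic to \(\K\).
\end{theoremitems}
\end{lemma}

\begin{proof}
Let \(Q\) be a quadratic form that vanishes only at zero. Its graph is a cap. Indeed, a vertical line meets the graph once, and on any other line the defining equation has degree exactly two. We take \(Q(u)=u^2\) on \(\K\), and the norm form of the quadratic extension on \(\K^2\). This gives caps of size \(r\) in \(\K^2\) and of size \(r^2\) in \(\K^3\). A product of caps is a cap, since three collinear points project in each factor either to one point or to three collinear points. This proves~\ref{pre:cap-size}.

If \(u\) ranges over a cap in \(\K^{h-1}\), any three of the vectors \((1,u)\) are linearly independent. The subgroups \(\K(1,u)\) give~\ref{pre:cap-group}.
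\end{proof}

\subsection{Reduction to a family of projections}\label{pre:reduction}
For a finite set \(L\) of lines, write
\[
 X=\{(t,\ell(t)):t\in T,\ \ell\in L\}
\]
for the set of points that it occupies at the times in \(T\).

\begin{proposition}\label{pre:proj}
Let \(L\) be a nonempty finite set of lines with no triangle over \(T\). Let \((C_t)_{t\in T}\) be a \(3\)-independent family of subgroups of a finite group \(A\). There are a finitely presented group \(\Lambda\) and projections \((e_{t,x})_{(t,x)\in X}\) and \((f_\ell)_{\ell\in L}\) in \(\VN(\Lambda)\) with the following properties.
\begin{theoremitems}
\item\label{pre:proj-trace} \(\tau(e_{t,x})=1/|C_t|\) and \(\tau(f_\ell)=1/|A|\).
\item\label{pre:proj-order} \(f_\ell\le e_{t,\ell(t)}\) for every \(t\in T\).
\item\label{pre:proj-indep} The projections \(e_{t,x}\) are pairwise uncorrelated. The projections \(f_\ell\) and \(f_{\ell'}\) are uncorrelated whenever \(\ell\) and \(\ell'\) do not meet at a time in \(T\).
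\end{theoremitems}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:wave} assuming Proposition~\ref{pre:proj}]
We first estimate the sum of the projections \(f_\ell\) through a point. We then construct a wave whose norm at each time is determined by these sums.

Put \(k=\lfloor2n/3\rfloor\). Let \(h=4\) if \(k=2\), and let \(h=3\) otherwise, so that \(\gamma_n=k/h\). Let \(r\) be the power of two with \(q^{\gamma_n}\le r<2q^{\gamma_n}\). In both cases \(r^{h-2}\ge q\). By Lemma~\ref{pre:caps}, the group \(A=\F_r^h\) has \(3\)-independent subgroups \((C_t)_{t\in T}\) of order \(r\), and there is a cap \(V\subset\F^n\) with \(q^k\) points. Apply Proposition~\ref{pre:proj} to \(L=\F^n\times V\). For all \(t\in\F\) and \(x\in\F^n\), put
\[
 S_t(x)=\sum_{\ell\in L,\ \ell(t)=x}f_\ell,\qquad
 \theta=\tau(S_t(x))=\frac{q^k}{r^h}\in\Bigl[\frac1{16},1\Bigr].
\]
If \(t\notin T\), two distinct lines in this sum meet at time \(t\) and hence at no time in \(T\). Their projections are uncorrelated, so \eqref{pre:spread} applies. If \(t\in T\), the sum is supported by \(e_{t,x}\), so \eqref{pre:concentrated} applies. For \(2\le p\le4\) we obtain
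\begin{equation}\label{pre:S}
 \begin{aligned}
 \|S_t(x)\|_{p/2}&\le\|S_t(x)\|_2\le\sqrt2&&(t\notin T),\\
 \|S_t(x)\|_{p/2}&\ge\tfrac1{16}\,r^{1-2/p}&&(t\in T).
 \end{aligned}
\end{equation}

\medskip
Let \(\M\) be the algebra of matrices over \(\VN(\Lambda)\) indexed by the disjoint union of \(\F^n\) and \(L\). Give it the trace \(q^{-n}\operatorname{Tr}\otimes\tau\), and write \(E_{a,b}\) for its matrix units. Define
\begin{equation}\label{pre:F}
 F_0(z)=q^{-n/2}\sum_{\eta\in\F^n}\ \sum_{\ell=(y,v)\in L}
   \chi\bigl(z\cdot(\eta-v/2)-\eta\cdot y\bigr)\,E_{\eta,\ell}\otimes f_\ell .
\end{equation}
The entry in position \((\eta,\ell)\) has frequency \(\eta-v/2\). Its phase in \(U(t)F_0(z)\) is therefore
\[
 (z\cdot\eta+t\,\eta\cdot\eta)\;-\;\eta\cdot\ell(t)\;+\;(t\,v\cdot v/4-z\cdot v/2).
\]
The first term depends only on the row, and the last only on the column. We remove them by multiplying on the left and on the right by diagonal unitaries. The remaining matrix is \(\Phi M_t\), where
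\[
 \Phi=q^{-n/2}\sum_{\eta,x\in\F^n}\chi(-\eta\cdot x)E_{\eta,x}\otimes1,\qquad
 M_t=\sum_{\ell\in L}E_{\ell(t),\ell}\otimes f_\ell .
\]
The Fourier matrix \(\Phi\) is unitary on the block indexed by \(\F^n\), and
\(M_tM_t^*=\sum_xE_{x,x}\otimes S_t(x)\). Consequently, for every \(t\) and \(z\),
\begin{equation}\label{pre:identity}
 \|U(t)F_0(z)\|_{L^p(\M)}^p=\E_x\,\tau\bigl(S_t(x)^{p/2}\bigr).
\end{equation}
By~\eqref{pre:S}, the norm \(\|U(t)F_0\|_p\) is at most \(2^{1/4}\) for \(t\notin T\) and at least \(\frac14r^{1/2-1/p}\) for \(t\in T\). Since \(4\cdot2^{1/4}<5\), the function \(F=2^{-1/4}F_0\) satisfies~\eqref{intro:wave}.
\end{proof}

\begin{remark}\label{pre:plane}
No such wave exists for \(n=1\) and large \(q\) when \(T=\F^*\). Write \(F(z)=\sum_\xi a_\xi\chi(z\xi)\). The equations \(\xi_1+\xi_3=\xi_2+\xi_4\) and \(\xi_1^2+\xi_3^2=\xi_2^2+\xi_4^2\) force \(\{\xi_1,\xi_3\}=\{\xi_2,\xi_4\}\). Hence, in every coefficient algebra,
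\[
 \E_t\|U(t)F\|_4^4=\|\E_z\,FF^*\|_2^2+\|\E_z\,F^*F\|_2^2-\sum_\xi\|a_\xi\|_4^4\le2\|F\|_4^4 .
\]
Interpolation with Plancherel's identity and with the kernel bound \(q^{1/2}\) at \(p=\infty\) gives~\eqref{intro:ls}.
\end{remark}

\section{Amalgams of finite groups: proof of Proposition~\ref{pre:proj}}\label{sec:am}

We glue finite groups along a bipartite graph and show that the gluing creates no unintended intersections. Proposition~\ref{pre:proj} uses a graph of girth at least eight. Section~\ref{sec:sof} will use a graph of girth at least ten, for which the amalgam is hyperbolic.

\subsection{The development of a complex of groups}
Let \(K\) be a finite, simply connected, two-dimensional simplicial complex. Suppose that its triangles are geodesic triangles in the plane of constant curvature \(\kappa\le0\), glued by isometries of their sides. A \emph{simple complex of groups} assigns a group \(G_\sigma\) to each simplex \(\sigma\), together with compatible injections \(G_\sigma\to G_{\sigma'}\) for \(\sigma'\subset\sigma\).

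The \emph{developed link} at a vertex \(u\) is the following metric graph. Its vertices are the pairs consisting of an edge \(\epsilon\ni u\) and a coset in \(G_u/G_\epsilon\). Its edges are the pairs consisting of a triangle \(\sigma\ni u\) and a coset in \(G_u/G_\sigma\). Incidence is given by inclusion of simplices and of cosets, and the length of an edge is the angle of \(\sigma\) at \(u\). We use the following theorem, which combines the link condition with the developability theorem in~\cite[II.5.6 and II.12.28]{bh}.

\begin{theorem}\label{am:bh}
Suppose that no developed link contains an embedded cycle of length less than \(2\pi\). Then every \(G_\sigma\) embeds in the direct limit \(\Lambda\) of the system \((G_\sigma)\). The group \(\Lambda\) acts by simplicial isometries on a \(\mathrm{CAT}(\kappa)\) complex \(D\supset K\). Every orbit meets \(K\) in exactly one point, and \(G_\sigma\) is the stabilizer of each interior point of \(\sigma\).
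\end{theorem}

\subsection{Gluing along a graph of large girth}
Let \(\I\) be a finite simple bipartite graph with vertex classes \(X\) and \(Z\) and without isolated vertices. Attach a finite group \(C_x\) to each \(x\in X\) and a finite group \(A_z\) to each \(z\in Z\). To each edge \(xz\) attach an injective homomorphism \(C_x\to A_z\). The \emph{amalgam} \(\Lambda\) is the quotient of the free product of all these groups that identifies each element of \(C_x\) with all its images. It is finitely presented.

\begin{lemma}\label{am:lemma}
Suppose that \(\I\) has no cycle of length less than \(2g\), where \(g\in\{4,5\}\). Suppose also that, for each \(z\in Z\), the images in \(A_z\) of the groups at the neighbors of \(z\) are \(3\)-independent.
\begin{theoremitems}
\item\label{am:embed} Every \(A_z\) embeds in \(\Lambda\).
\item\label{am:meet} In \(\Lambda\) we have \(C_x\cap C_{x'}=\{1\}\) for \(x\ne x'\). We have \(A_z\cap A_{z'}=\{1\}\) whenever \(z\) and \(z'\) have no common neighbor.
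\item\label{am:hyp} If \(g=5\), then \(\Lambda\) acts properly and cocompactly on a two-dimensional \(\mathrm{CAT}(-1)\) complex. In particular, it is word-hyperbolic.
\end{theoremitems}
\end{lemma}

\begin{proof}
We realize \(\Lambda\) as a direct limit over the cone on \(\I\) and check the three kinds of links. The intersections are then read off from geodesics in the development.

Let \(K\) be the cone on \(\I\), with apex \(o\). It is contractible and has one triangle \(oxz\) for each edge \(xz\) of \(\I\). Give each triangle the angles
\[
 \pi/g\ \text{ at }o,\qquad \pi/2\ \text{ at }x,\qquad \pi/4\ \text{ at }z.
\]
For \(g=4\) we use congruent Euclidean triangles. For \(g=5\) the angle sum is less than \(\pi\), and we use hyperbolic triangles. Assign the trivial group to every simplex containing \(o\). Assign \(C_x\) to the vertex \(x\) and to every edge \(xz\), and assign \(A_z\) to the vertex \(z\). The direct limit of this system is \(\Lambda\).

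The developed link at \(o\) is \(\I\). Its cycles have at least \(2g\) edges of length \(\pi/g\). The developed link at \(x\) is the complete bipartite graph between the elements of \(C_x\) and the neighbors of \(x\). Its cycles have at least four edges of length \(\pi/2\).

The developed link at \(z\) joins each \(a\in A_z\) to the cosets \(aC_x\), one for each neighbor \(x\) of \(z\). An embedded cycle with \(2m\) edges gives a relation
\[
 c_1c_2\cdots c_m=1,\qquad c_j\in C_{x_j}\setminus\{1\},
\]
in which cyclically consecutive indices \(x_j\) are different. For \(m=2\) or \(m=3\) all the indices are distinct, which contradicts \(3\)-independence. Thus every cycle has at least eight edges of length \(\pi/4\).

Theorem~\ref{am:bh} now applies and gives~\ref{am:embed}. The stabilizers are finite and \(K\) is finite, so \(D\) is locally finite and the action is proper and cocompact. This gives~\ref{am:hyp}.

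\medskip
For~\ref{am:meet}, suppose that \(a\ne1\) fixes two distinct vertices \(u,u'\) of \(\I\). The map \(D\to K\) that sends a point to the representative of its orbit is isometric on each simplex and is the identity on \(K\). It does not increase the lengths of paths. Geodesics in \(D\) are unique, so the geodesic from \(u\) to \(u'\) equals its image and lies in \(K\). By uniqueness again, \(a\) fixes this geodesic pointwise.

The points of \(K\setminus\I\) have trivial stabilizers. The geodesic is therefore an embedded edge path in \(\I\). If it contained two vertices of \(X\), it would contain a subpath \(x,z,x'\) with \(x\ne x'\). Then \(a\) would lie in \(C_x\cap C_{x'}\) inside \(A_z\), and that intersection is trivial. Hence the path contains at most one vertex of \(X\). It follows that \(u,u'\) do not both lie in \(X\), and that they have a common neighbor if both lie in \(Z\).
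\end{proof}

\begin{proof}[Proof of Proposition~\ref{pre:proj}]
Let \(\I\) be the incidence graph between the points of \(X\) and the lines of \(Z=L\). It has no cycle of length four, since two lines meet at most once. A line has only one point at each time, so a cycle of length six would be a triangle over \(T\). Thus \(\I\) has girth at least eight.

Attach a copy \(C_{t,x}\) of \(C_t\) to the point \((t,x)\), and a copy \(A_\ell\) of \(A\) to the line \(\ell\). Along each edge use the inclusion \(C_t\subset A\). Lemma~\ref{am:lemma} applies with \(g=4\). Put \(e_{t,x}=P_{C_{t,x}}\) and \(f_\ell=P_{A_\ell}\). The three assertions follow from~\eqref{pre:averaging} and from parts~\ref{am:embed} and~\ref{am:meet} of the lemma.
\end{proof}

This completes the proof of Theorem~\ref{thm:wave}.

\section{Multiplier, extension and maximal estimates}\label{sec:app}

Different choices of \(T\) in Theorem~\ref{thm:wave} give the lower bounds of Corollary~\ref{cor:fail}. For the maximal function we return to the projections. We end with the consequence for matrix coefficients.

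\begin{proof}[Proof of Corollary~\ref{cor:fail}]
For~\ref{cor:ls}, take \(T=\F^*\). Then \(\|F\|_p\le1\), and the lower bound in~\eqref{intro:wave} holds for at least two thirds of the times. For \(p>2\), the inequality \(\gamma_n(1/2-1/p)>\sigma(p)\) is equivalent to \((n-\gamma_n)(1/2-1/p)<1/p\), that is, to \(p<p_n\).

For~\ref{cor:br}, checking on characters gives
\[
 (\Pi G)(t)=U(t)\,\E_s\,U(-s)G(s).
\]
Take \(|T|=(q-1)/2\) and \(G(s)=1_{s\notin T}\,U(s)F\). Then \(\|G\|_p\le1\) and \((\Pi G)(t)=\frac{q+1}{2q}U(t)F\). The lower bound in~\eqref{intro:wave} holds for at least one third of the times.

For~\ref{cor:ext}, let \(t\ne0\). The Gauss sum \(g_t=\sum_{a\in\F}\chi(ta^2)\) has modulus \(q^{1/2}\). Completing the square in the kernel of \(U(t)\) gives
\begin{equation}\label{app:pseudo}
 \begin{aligned}
 U(t)F(z)&=g_t^n\,\E_{z'}\,\chi\Bigl(-\frac{(z-z')\cdot(z-z')}{4t}\Bigr)F(z')\\
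 &=g_t^n\,\chi\Bigl(-\frac{z\cdot z}{4t}\Bigr)\,\mathcal EF\Bigl(-\frac1{4t},\frac z{2t}\Bigr).
 \end{aligned}
\end{equation}
The map \((t,z)\mapsto(-1/(4t),z/(2t))\) permutes \(\F^*\times\F^n\). Therefore
\[
 \sum_{t,z}\|\mathcal EF(t,z)\|_{L^p(\M)}^p\ge q^{n-np/2}\sum_{t\ne0}\|U(t)F\|_p^p .
\]
With \(T=\F^*\), the \(p\)-th root of the right side is at least
\(cq^{(n+1)/p-n/2+\gamma_n(1/2-1/p)}\). This is the stated power.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nikodym}]
Use the projections from the proof of Theorem~\ref{thm:wave} with \(T=\F^*\), and put \(f_{y,v}=0\) for \(v\notin V\). We have \(\tau(e_{t,x})=1/r\le q^{-\gamma_n}\). Since \(\theta\ge1/16\), the second inequality in~\eqref{pre:spread} gives \(\tau(\bigvee_vf_{y,v})\ge1/17\). This proves~\eqref{intro:nikodym}.

We have \(\|w\|_s\le q^{-\gamma_n/s}\) and \(N_vw(y)\ge\frac12f_{y,v}\). Suppose that \(W\ge N_vw\) for all \(v\). The exponent conjugate to \(s\) is at most two, so H\"older's inequality and~\eqref{pre:S} give, for each \(y\),
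\[
 \sqrt2\,\|W(y)\|_s\ge\tau\bigl(W(y)S_0(y)\bigr)
 =\sum_v\tau\bigl(W(y)f_{y,v}\bigr)\ge\frac\theta2\ge\frac1{32}.
\]
Hence \(\|W\|_s\ge1/50\).
\end{proof}

A group \(\Lambda\) is \emph{hyperlinear} if \(\VN(\Lambda)\) has a trace-preserving embedding in a tracial ultraproduct of matrix algebras.

\begin{corollary}\label{app:matrix}
Let \(n\ge3\) and \(2<p<p_n\). Suppose that \eqref{intro:ls} holds for complex matrices, with a constant independent of their size. Then for all sufficiently large \(q\), the group of Theorem~\ref{thm:wave} with \(T=\F^*\) is not hyperlinear.
\end{corollary}

\begin{proof}
If the group is hyperlinear, then \(\M\), with its trace normalized, embeds in such an ultraproduct. Lift each of the finitely many values \(F(z)\) to a bounded sequence of matrices. The \(L^p\) norm of each linear combination of these values is the limit of the corresponding matrix norms. Thus \eqref{intro:ls} holds for \(F\) with the matrix constant. For small \(\varepsilon\) and large \(q\) this contradicts~\eqref{intro:wave}.
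\end{proof}

\section{Sums and differences in the plane}\label{sec:arith}

To reach the exponent two in Theorem~\ref{thm:arith}, we need both inputs of Proposition~\ref{pre:proj} to be almost extremal. Behrend's construction gives a dense set of lines without triangles. Symmetric groups on such sets give \(3\)-independent subgroups of order \(|A|^{1/2-o(1)}\). The latter step adapts an idea of Cohn and Umans, who used symmetric groups on triangular arrays to obtain three such subgroups~\cite{cu}.

Rescaling the velocities, we may assume that \(T\subset\Z\). Put \(H=2\max_{t\in T}|t|\) and \([m]=\{0,\ldots,m-1\}\). Constants in this section may depend on \(T\).

\begin{lemma}\label{ar:behrend}
For each \(\delta>0\) and all sufficiently large \(m\), there is a set \(V_m\subset[m]\) with \(|V_m|\ge m^{1-\delta}\) such that the lines in \([m]\times V_m\) form no triangle over \(T\).
\end{lemma}

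\begin{proof}
We follow~\cite{behrend}. After relabeling, \eqref{pre:triangle} reads \(av_1+bv_2=(a+b)v_3\), with integers \(a,b\ge1\) and \(a+b\le H\). Fix an integer \(k>2/\delta\), and let \(R\) be the largest integer with \((HR)^k\le m\). Consider the integers with \(k\) digits in base \(HR\), all of them less than \(R\). At least \(R^{k-2}/k\) of these have the same sum of squares of digits. Let \(V_m\) be such a class. For large \(m\) it has at least \(m^{1-\delta}\) elements.

No carrying occurs in the equation \(av_1+bv_2=(a+b)v_3\), so the digit vectors satisfy it too. They lie on a sphere, and hence they coincide.
\end{proof}

\begin{lemma}\label{ar:groups}
For each \(\delta>0\) there are arbitrarily large finite groups \(A\) with \(3\)-independent subgroups \((C_t)_{t\in T}\) of order at least \(|A|^{1/2-\delta}\).
\end{lemma}

\begin{proof}
Let \(S=[m]\times V_m\), and let \(A\) be the group of all permutations of \(S\). Let \(C_t\) consist of the permutations that preserve the function \(\ell\mapsto\ell(t)\). A line is determined by its positions at two times, so \(C_t\cap C_{t'}=\{1\}\) for \(t\ne t'\).

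Suppose that \(c_1c_2c_3=1\), where \(c_j\in C_{t_j}\) and the times are distinct. For \(\ell\in S\), the three lines \(\ell\), \(c_3\ell\) and \(c_2c_3\ell\) meet cyclically at the times \(t_3,t_2,t_1\). They do not form a triangle, so two of them coincide. The third agrees with these at two times and therefore coincides with them. Thus \(c_3\ell=\ell\) for every \(\ell\), and \(c_3=1\). This proves \(3\)-independence.

The function \(\ell\mapsto\ell(t)\) takes at most \(Cm\) values. Let \(n_x\) denote the sizes of its nonempty fibers. By the bound \(n!\ge(n/e)^n\) and convexity,
\[
 \log|C_t|=\sum_x\log n_x!\ge|S|\log\frac{|S|}{eCm}\ge|S|\log\frac{m^{1-\delta}}{eC}.
\]
On the other hand, \(\log|A|\le|S|\log|S|\le2|S|\log m\). The ratio is at least \(1/2-\delta\) for large \(m\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arith}]
For the upper bound, fix distinct \(t,t'\in T\). If a projection \(f\) lies below projections \(e\) and \(e'\), then \(f\le ee'e\), so \(\tau(f)\le\tau(ee')\). The map \((y,v)\mapsto(y+tv,y+t'v)\) is injective. Hence
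\[
 N_0\le\sum_{y,v}\tau(f_{y,v})\le\sum_{x,x'}\tau(e_{t,x}e_{t',x'})\le N_T^2 .
\]

For the lower bound, fix a small \(\delta>0\) and take a large group \(A\) from Lemma~\ref{ar:groups}. Put \(M=\lceil|A|^{1/(1-\delta)}\rceil\), and choose \(V\subset V_M\) with \(|V|=|A|\). Apply Proposition~\ref{pre:proj} to \(L=[M]\times V\), and extend both families of projections by zero.

Since \(0\notin T\), the projections \((f_{y,v})_{v\in V}\) are pairwise uncorrelated for each \(y\in[M]\). Their traces sum to one. By~\eqref{pre:spread},
\[
 N_0\ge M/2 .
\]
At each \(t\in T\) there are at most \(CM\) nonzero projections \(e_{t,x}\). They are pairwise uncorrelated and have trace \(1/|C_t|\). By~\eqref{pre:spread} again,
\[
 N_T\le1+CM|A|^{\delta-1/2}\le C'M^{1/2+2\delta}.
\]
Choose \(\delta\) so that \((2-\varepsilon)(1/2+2\delta)<1\), and let \(|A|\to\infty\). Then \(N_0\ge N_T^{2-\varepsilon}\), and \(N_T\ge N_0^{1/2}\) tends to infinity.
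\end{proof}

\section{A nonsofic hyperbolic group}\label{sec:sof}

We prove Theorem~\ref{thm:sofic} with a variant of the amalgam behind Theorem~\ref{thm:nikodym}. The groups of the lines through a point at time zero will now generate their direct product. This lets us compute the relevant dimension over \(\F\). It also requires larger girth, which we obtain by choosing the lines at random.

Throughout this section,
\begin{equation}\label{sof:param}
 n=61,\qquad q\text{ is a prime with }q>3\cdot2^nn!,\qquad \mu=q^7 .
\end{equation}

\subsection{The configuration and its amalgam}
For each \(y\in\F^n\) we choose velocities \(v_{y,1},\ldots,v_{y,\mu}\in\F^n\). These define a bipartite multigraph between \(\F^n\) and \(\F^*\times\F^n\). For every label \((i,t)\), with \(1\le i\le\mu\) and \(t\in\F^*\), it has an edge from \(y\) to \((t,y+tv_{y,i})\).

\begin{lemma}\label{sof:girth}
There are a choice of velocities and a set \(Y\subset\F^n\) with \(|Y|\ge q^n/2\) such that the edges at the vertices of \(Y\) form a simple graph of girth at least ten.
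\end{lemma}

\begin{proof}
Choose the velocities independently and uniformly. We count cycles of length \(2k\) for \(1\le k\le4\), regarding a double edge as a cycle of length two. Such a cycle visits distinct vertices \(y_1,\ldots,y_k\in\F^n\). At \(y_j\) it uses two different labels \((i_j,t_j)\) and \((i_j',t_{j+1})\), with indices modulo \(k\). Writing
\[
 a_j=y_j+t_jv_{y_j,i_j},\qquad b_j=y_j+t_{j+1}v_{y_j,i_j'},
\]
we see that the cycle closes only if \(b_j=a_{j+1}\) for every \(j\).

Fix the labels. The velocities at distinct vertices are independent. The expected number of cycles with these labels is therefore at most \(q^{nk}P\), where \(P\) is the probability of the \(k\) equations when the \(y_j\) are independent and uniform and each \(j\) has its own independent velocities. In that model the \(2k\) vectors \(a_j,b_j\) are independent and uniform. This is clear when \(i_j\ne i_j'\), because the times are nonzero. When \(i_j=i_j'\) we have \(t_j\ne t_{j+1}\), and a uniform line has independent uniform positions at two times. Thus \(P=q^{-nk}\).

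There are at most \((\mu^2q)^k\) choices of labels. The expected number of short cycles is at most \(4(\mu^2q)^4=4q^{60}\le q^n/2\). Fix a choice of velocities with no more short cycles than this, and remove one vertex of \(\F^n\) from each of them.
\end{proof}

Let \(\I\) be the graph of Lemma~\ref{sof:girth}. Its vertex classes are \(Y\) and the set \(X\subset\F^*\times\F^n\) of neighbors of \(Y\). By Lemma~\ref{pre:caps}\ref{pre:cap-group}, the group \(A=\F_{q^2}^3\) has \(3\)-independent subgroups \((C_t)_{t\in\F^*}\) of order \(q^2\). Attach a copy \(C_x\) of \(C_t\) to each point \(x\in X\) with time \(t\). Attach to each \(y\in Y\) the group
\[
 B_y=A_{y,1}\times\cdots\times A_{y,\mu},\qquad A_{y,i}\cong A .
\]
Along the edge with label \((i,t)\), embed \(C_t\) in the factor \(A_{y,i}\). These subgroups of \(B_y\) are \(3\)-independent, as one sees by projecting a relation to each factor.

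Let \(\Lambda\) be the amalgam. By Lemma~\ref{am:lemma} with \(g=5\), it is word-hyperbolic, it has the action stated in Theorem~\ref{thm:sofic}, and it contains every \(B_y\).

\subsection{The polynomial method for approximate actions}\label{sof:poly}
Let \(\Omega\) be a nonempty finite set, and let \(\pi\) be any map from \(\Lambda\) to the permutations of \(\Omega\). For a finite subset \(\Sigma\subset\Lambda\), let \(\Omega_\Sigma\) be the set of points \(\omega\) such that
\[
 \pi(a)\pi(b)\omega=\pi(ab)\omega\quad(a,b\in\Sigma),\qquad
 \pi(a)\omega\ne\omega\quad(a\in\Sigma\setminus\{1\}).
\]
The group is \emph{sofic} if, for every finite \(\Sigma\) and every \(\varepsilon>0\), there is such a map with \(|\Omega_\Sigma|\ge(1-\varepsilon)|\Omega|\).

Suppose that \(H\) is a finite subgroup and \(\omega\in\Omega_H\). The first condition gives \(\pi(1)\omega=\omega\) and shows that \(\pi\) defines an action of \(H\) on the set \(\pi(H)\omega\). The second shows that this action is free. Thus \(\Omega_H\) is a disjoint union of free \(H\)-orbits. If \(H'\subset H\), then \(\Omega_H\subset\Omega_{H'}\).

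\begin{proposition}\label{sof:main}
For every \(\Omega\) and \(\pi\), there is \(y\in Y\) with \(|\Omega_{B_y}|<(1-1/q)|\Omega|\).
\end{proposition}

\begin{proof}
Suppose not. We adapt Dvir's argument~\cite{dvir} to families of polynomials indexed by \(\Omega\). A small number of linear conditions at nonzero times will force a large number of conditions at time zero.

Put \(m=(q-1)/2\). Let \(\mathcal P\) be the \(\F\)-vector space of families \(P=(P_\omega)_{\omega\in\Omega}\) of polynomials of degree at most \(m\) on \(\F\times\F^n\). Define
\[
 \rho:\mathcal P\to\F^{Y\times\Omega},\qquad \rho(P)=(P_\omega(0,y))_{y,\omega}.
\]
By the Schwartz--Zippel lemma, a nonzero polynomial of degree at most \(m\) on \(\F^n\) has at most \(mq^{n-1}<|Y|\) zeros. Hence
\begin{equation}\label{sof:lower}
 \operatorname{rank}\rho=\binom{m+n}n|\Omega|\ge\frac{q^n}{2^nn!}\,|\Omega|>3q^{n-1}|\Omega|,
\end{equation}
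where the last step uses~\eqref{sof:param}.

Let \(\mathcal P_0\subset\mathcal P\) be the subspace defined by the conditions
\begin{equation}\label{sof:conditions}
 \sum_{\omega\in O}P_\omega(x)=0
 \qquad\text{for every }x\in X\text{ and every }C_x\text{-orbit }O\subset\Omega_{C_x}.
\end{equation}
There are at most \(q^{n+1}\) points \(x\), and each orbit has \(q^2\) elements. Thus \(\mathcal P_0\) has codimension at most \(q^{n-1}|\Omega|\).

Fix \(P\in\mathcal P_0\), \(y\in Y\) and \(1\le i\le\mu\). Let \(O\subset\Omega_{B_y}\) be an orbit of \(A_{y,i}\). For \(t\ne0\) and \(x=(t,y+tv_{y,i})\), the group \(C_x\) lies in \(A_{y,i}\), so \(O\) is a disjoint union of \(C_x\)-orbits in \(\Omega_{C_x}\). By~\eqref{sof:conditions}, the polynomial
\[
 t\longmapsto\sum_{\omega\in O}P_\omega(t,y+tv_{y,i})
\]
vanishes at all \(q-1\) nonzero times. Its degree is at most \(m<q-1\), so it also vanishes at \(t=0\).

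Let \(W_y\subset\F^\Omega\) consist of the functions with sum zero on every \(A_{y,i}\)-orbit in \(\Omega_{B_y}\), for every \(i\). We have shown that \(\rho(\mathcal P_0)\subset\bigoplus_{y\in Y}W_y\). Each \(B_y\)-orbit in \(\Omega_{B_y}\) is a copy of \(A^\mu\). The functions on \(A^\mu\) with sum zero in each coordinate form the \(\mu\)-th tensor power of the space of functions on \(A\) with sum zero. This space has dimension \((|A|-1)^\mu\). Since \(|A|=q^6\), and at most \(|\Omega|/q\) points lie outside \(\Omega_{B_y}\),
\[
 \dim W_y\le\bigl((1-q^{-6})^{\mu}+q^{-1}\bigr)|\Omega|
 \le(e^{-q}+q^{-1})|\Omega|\le\frac2q\,|\Omega| .
\]
Consequently
\[
 \operatorname{rank}\rho\le\operatorname{codim}\mathcal P_0+\sum_{y\in Y}\dim W_y\le3q^{n-1}|\Omega|,
\]
which contradicts~\eqref{sof:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sofic}]
Take \(\Sigma=\bigcup_{y\in Y}B_y\). Then \(\Omega_\Sigma\subset\Omega_{B_y}\) for every \(y\). By Proposition~\ref{sof:main}, the condition for soficity fails for this \(\Sigma\) and \(\varepsilon=1/q\).

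If \(\Lambda\) had a torsion-free subgroup of finite index, it would have a normal one, say \(\Lambda_0\). Every \(B_y\) would then act freely on the finite set \(\Omega=\Lambda/\Lambda_0\). This gives \(\Omega_{B_y}=\Omega\) for all \(y\), again contrary to Proposition~\ref{sof:main}.
\end{proof}

\end{document}
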